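# Multiple mixing for semisimple groups with polynomial dependence on the order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Björklund, Einsiedler and Gorodnik proved exponential mixing of all orders for semisimple groups acting on homogeneous spaces. Their exponent decreases at least factorially with the order $k$. We obtain the exponent $k^{-p}$, with a leading constant independent of $k$, for all Lipschitz functions of $k$ variables. For such functions a polynomial loss is unavoidable. Along a split Cartan subgroup of any rank, we obtain an exponent independent of $k$ for product functions.

## 1. Results

Let $L$ be a connected Lie group, $\Gamma<L$ a lattice, and $X=\Gamma\backslash L$, with invariant probability measure $m$. Let $G<L$ be a noncompact connected semisimple Lie subgroup with finite centre and Iwasawa decomposition $G=UAK$. As in [BEG], assume *strong spectral gap*: the representation of each noncompact simple factor of $G$ on $L^2_0(X)$ is isolated from the trivial one.

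Fix a left-invariant Riemannian metric on $L$. It induces metrics on $X$ and $G$. Put $|g|=d_G(1,g)$ and give $X^k$ the maximum metric. Functions are real-valued, and $\|\phi\|_{\rm Lip}$ is the larger of $\sup|\phi|$ and the Lipschitz constant.

A tuple $g\in G^k$ is *$R$-separated* if $d_G(g_i,g_j)\ge R$ for $i\ne j$. A *coupling* is a probability measure on $X^k$ whose marginals all equal $m$. It is *invariant* if the diagonal action of $G$ preserves it. We write $\xi g$ for the image of $\xi$ under $(x_i)\mapsto(x_ig_i)$. For the diagonal coupling,
$$\xi g(\phi_1\otimes\dots\otimes\phi_k)=\int_X\phi_1(xg_1)\cdots\phi_k(xg_k)\,dm(x).$$

### Previous results

Mozes [M] proved mixing of all orders without a rate. Björklund, Einsiedler and Gorodnik [BEG, Theorems 1.1 and 1.2] proved, for invariant $\xi$ and $R$-separated $g$,
$$\Big|\xi g(\textstyle\bigotimes\phi_i)-\prod m(\phi_i)\Big|\le C_ke^{-\delta_kR}\prod\mathcal S_{d_k}(\phi_i),$$
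where the $\mathcal S_d$ are Sobolev norms. Their step from $k-1$ to $k$ multiplies the exponent by at most $1/k$, so the exponent it produces is $O(1/k!)$. I know of no better published bound for general tuples.

For tuples in $A$, Wang [W] recently obtained an explicit exponent of size $c/(k-1)$. For powers of a single element of $A$, she obtained an exponent independent of $k$.

### New results

**Theorem 1.** There is $p$, depending only on $G$, $X$ and the metric, such that for every $k\ge2$, every invariant coupling $\xi$, every $R$-separated $g\in G^k$ and every bounded Lipschitz $\Phi$ on $X^k$,
$$|\xi g(\Phi)-m^k(\Phi)|\le 6\,e^{-R/k^p}\,\|\Phi\|_{\rm Lip}.$$

A Sobolev norm of fixed order dominates the Lipschitz norm on $X$. So both theorems of [BEG] quoted above hold with $\delta_k=k^{-p}$ and with $d_k$ independent of $k$. The estimate remains nontrivial when $k$ is a small power of $R$.

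**Theorem 2.** There are $C,\delta>0$, independent of $k$, such that for every invariant coupling $\xi$, every $R$-separated $g\in A^k$, every $\Lambda\ge1$, and all $\phi_i$ with $|\phi_i|\le1$ and $\|\phi_i\|_{\rm Lip}\le\Lambda$,
$$\Big|\xi g(\textstyle\bigotimes\phi_i)-\prod m(\phi_i)\Big|\le Ck^2\Lambda e^{-\delta R}.$$

This removes the factor $1/(k-1)$ in higher rank, although we do not compute $\delta$. The proof works for any probability-preserving action with strong spectral gap, with Lipschitz constants measured along $G$-orbits.

Theorem 1 is optimal apart from the value of $p$.

**Proposition 3.** Let $\xi$ be the diagonal coupling and $R\ge k\ge2$. There are an $R$-separated $g\in G^k$ and $\Phi$ with $\|\Phi\|_{\rm Lip}\le1$ such that $|\xi g(\Phi)-m^k(\Phi)|\ge ce^{-CR/k}$, with $c,C>0$ independent of $k$ and $R$.

I do not know whether product functions admit an exponent independent of $k$ for all tuples in $G$.

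We also obtain a polynomial version of [BEG, Corollary 1.3].

**Corollary 4.** Let $G$ have no compact factors and let $\Gamma<G$ be an irreducible lattice. There is $p'$ such that for $k\ge2$, $0<\varepsilon\le1/2$ and every $k^{p'}\log(1/\varepsilon)$-separated tuple $(g_1,\dots,g_k)$, there are $g\in G$ and $\gamma_i\in\Gamma$ with $d_G(g_i,g\gamma_i)<\varepsilon$ for all $i$.

### Method

Each Cauchy–Schwarz step of the kind used in [BEG] loses a fixed proportion of the exponent. We nest only boundedly many such steps (§3) and do the remaining work with entropy.

Let $D_I(r)$ denote, informally, the entropy deficit of the coordinates in $I$ at resolution $e^{-r}$. We deform the tuple, without appreciably decreasing this deficit, until its coordinates split into two sets $I,J$ that can be moved separately (§§4–5). Taking $N$ almost independent translates of each set gives, roughly,
$$D_{I\cup J}(r)\le D_J(r)+N^{-1}D_I(CNr)+N^{-2}D_{I\cup J}(CNr)$$
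(§6). So the deficit grows superlinearly in $r$, which forces it to be small for $r=R/k^{O(1)}$ (§7).

Section 5 is inspired by the subcritical multislicing and submodularity arguments of Bénard–He [BH]; see also Lin [Lin]. It uses the Kaimanovich–Vershik entropy argument and a midpoint argument from discrete convex analysis [Mu]. The last step, from high entropy to equidistribution, follows a familiar pattern [BH, LMW].

## 2. Preliminaries

Constants $C,c>0$ may change from line to line and **never depend on $k$**. Let $\mathfrak g\subset\mathfrak l$ be the Lie algebras and $n=\dim L$. For $g\in G$ we have $c|g|-C\le\log\|\mathrm{Ad}\,g\|\le C|g|$, both on $\mathfrak g$ and on $\mathfrak l$.

By [KS, Corollary 3.2], as used in [BEG], matrix coefficients of smooth vectors in $L_0^2(X)$ are bounded by $Ce^{-c|g|}$ times Sobolev norms of a fixed order. Convolving with an approximate identity on $G$ gives $\beta\in(0,1/2]$ with
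$$\Big|\int\phi(xg)\psi(x)\,dm-m(\phi)m(\psi)\Big|\le C\|\mathrm{Ad}\,g\|^{-\beta}\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}.\tag{1}$$
This is our only dynamical input.

A *triple* means an $\mathfrak{sl}_2$-triple $(\mathsf e,\mathsf h,\mathsf f)$ in $\mathfrak g$, possibly zero. Only finitely many will be used, and constants may depend on them.

For a nonzero triple, let $Y=T\mathsf e$, or let $Y=\varepsilon(\mathsf h+2s\mathsf e)$ with $0<\varepsilon\le1$ and $\varepsilon|s|\ge T$. Applying $\mathrm{Ad}\exp(tY)$ to $\mathsf h$ shows that its norm is at least $cT|t|$ for $|t|\le1$. Hence
$$\int_0^1\!\!\int_0^1\Big|\int\phi(x\exp tY)\,\phi(x\exp t'Y)\,dm-m(\phi)^2\Big|\,dt\,dt'\le CT^{-\beta}\|\phi\|_{\rm Lip}^2.\tag{2}$$
For $Z\in\mathfrak g$, the curve $\exp(-s\mathsf e)\exp(sZ)$ has logarithmic derivative $\mathrm{Ad}(\exp(-s\mathsf e))(Z-\mathsf e)$. Thus
$$|\exp(-s\mathsf e)\exp(sZ)|\le C(1+|s|)^C\|Z-\mathsf e\|.\tag{3}$$

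**Noise.** All scales $\rho,r$ below exceed a large constant $r_0$. A *noise of scale $\rho$* is $\omega=\exp(e^{-\rho}Y)$, where $Y$ has a fixed smooth, compactly supported density on $\mathfrak l$. Noises are always independent of everything else. Let $P_\rho(x,\cdot)$ be the density of $x\omega$. Then $m(P_\rho(\cdot,z))=1$, and there is a function $w\ge1$ with
$$\|P_\rho(\cdot,z)\|_{\rm Lip}\le Ce^{(n+1)\rho}w(z),\qquad m(w^c)<\infty.\tag{4}$$

Indeed, let $\varrho(z)$ be the minimum of $1$ and $\inf\{\|Y\|:Y\ne0,\ z\exp Y=z\}$, and put $w=\varrho^{-n}$. By packing, at most $Cw(z)$ elements $l$ near the identity satisfy $xl=z$. This gives the first bound. Conjugation gives $w(z)\le Ce^{Cd(z,x_0)}$ for a base point $x_0$. Now apply (1), with $|g|=t-2$, to a bump of radius $1$ at $x_0$ and a cutoff of $\{d(\cdot,x_0)>t\}$. The correlation vanishes, so this set has measure at most $Ce^{-ct}$. The second bound follows.

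## 3. Removing a character

Let $\delta:\mathbb N\to(0,1]$ be nonincreasing. A subgroup $Q<G$ *has rate $\delta$* if the estimate of Theorem 2, with exponent $\delta(k)$, holds for all $k\geq 1$, $R>0$ and $R$-separated tuples in $Q^k$. The trivial group has rate $1$, since only $k=1$ occurs.

**Lemma 5.** Let $E\neq0$ be a restricted root vector, and suppose $\mathrm{Ad}(g^{-1})E=e^{\chi(g)}E$ for $g\in Q$. Suppose $Q$ contains a one-parameter group $b(t)$ with $\chi(b(t))=t$. If $\ker\chi$ has rate $\delta$, then $Q$ has rate $c\delta$.

*Proof.* Put $\eta=\xi g$ and $\delta=\delta(k)$. A common left translation of the $g_i$ does not change $\eta$, so we may assume $0=\chi(g_1)\ge\chi(g_i)$ for all $i$. It suffices to show that
$$|\eta(\textstyle\bigotimes\phi_i)|\le Ck\Lambda e^{-c\delta R}\quad\text{when }m(\phi_1)=0,$$
since we can then subtract means and remove the coordinates one at a time.

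Let $\tau=c_0\delta R$ with $c_0$ small. Put $I=\{i:\chi(g_i)\ge-2\tau\}$ and $v_i=e^{\tau+\chi(g_i)}$. The flow $(y_i)\mapsto(y_i\exp(sv_iE))$ preserves $\eta$, and $v_i\le e^{-\tau}$ outside $I$. Averaging over $s\in[0,1]$ and using Cauchy–Schwarz gives
$$|\eta(\textstyle\bigotimes\phi_i)|\le Ck\Lambda e^{-\tau}+\Big(\displaystyle\int_0^1\!\!\int_0^1\eta\big(\textstyle\bigotimes_{i\in I}\psi_i^{s,s'}\big)\,ds\,ds'\Big)^{1/2},$$
where $\psi_i^{s,s'}(x)=\phi_i(x\exp sv_iE)\,\phi_i(x\exp s'v_iE)$.

For $i\in I$ write $g_i=g_i'\,b(\chi(g_i))$ and absorb the last factor into $\psi_i^{s,s'}$. The resulting functions are bounded by $1$ and have Lipschitz norm at most $C\Lambda e^{C\tau}$. The $g_i'\in\ker\chi$ are $R/2$-separated. By hypothesis and (2), the double integral is at most
$$\iint|m(\psi_1^{s,s'})|\,ds\,ds'+Ck^2\Lambda e^{C\tau-\delta R/2}\le C\Lambda^2e^{-\beta\tau}+Ck^2\Lambda e^{-\delta R/4}.\qquad\square$$

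**Proof of Theorem 2.** Let $\alpha_1,\dots,\alpha_d$ be the simple restricted roots. Apply Lemma 5 along the chain $A\supset\ker\alpha_1\supset\ker\alpha_1\cap\ker\alpha_2\supset\dots\supset\{1\}$. Its length does not depend on $k$. $\square$

## 4. Contracting and cutting a tuple

Let $\mathfrak s$ be a noncompact simple ideal of $\mathfrak g$. Fix a triple $(E,H,E^-)$ in which $E$ is a highest restricted root vector of $\mathfrak s$ and $H\in\mathrm{Lie}(A)$ is the coroot. Then $\mathrm{ad}\,H$ gives a grading $\mathfrak s=\mathfrak s_{-2}\oplus\dots\oplus\mathfrak s_2$. Put $\mathfrak v=\mathfrak s_1\oplus\mathfrak s_2$. We have
$$[E,\mathfrak v]=0,\qquad\mathfrak v\subset[E,\mathfrak s].\tag{5}$$
The group $U$ fixes $E$, and $UA$ preserves $\mathbb RE$, $\mathfrak v$ and $H+\mathfrak v$.

Let $S$ be the subgroup of $UA$ that fixes $E$ for every $\mathfrak s$. It is normalised by $A$. By Lemma 5, our main task is to find a rate for $S$.

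For $g\in S$ we have
$$\|\mathrm{Ad}\,g|_{\mathfrak s}\|\le C\|\mathrm{Ad}\,g|_{\mathbb RH+\mathfrak v}\|^C.\tag{6}$$
To see this, write $\mathrm{Ad}(g)H=H-Y_1-2Y_2=\mathrm{Ad}(\exp(Y_1+Y_2))H$ with $Y_j\in\mathfrak s_j$. The element $\exp(-Y_1-Y_2)g$ fixes $E$ and $H$, hence also $E^-$. So it satisfies a bound of the required form on $\mathfrak v+\mathbb RE^-$. This subspace generates $\mathfrak s$: it generates all $\mathfrak s_j$ with $j\ne0$, and these generate an ideal. This proves (6).

**Lemma 6.** There is a finite set $\mathcal T$ of triples with the following property. For every unit vector $Y\in\mathfrak v$ there is a map $\gamma_Y=\gamma$ from $[0,\infty)$ to the analytic subgroup of $\mathfrak s$ such that:

(a) $\gamma(0)=1$ and $|\gamma(t)^{-1}\gamma(t')|\le C(1+|t-t'|)$.

(b) The half-line $(0,\infty)$ splits into at most $C$ intervals. On each of them, with right endpoint $t_+\le\infty$, some nonzero triple in $\mathcal T$ satisfies
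$$\gamma(t)^{-1}\gamma(t')=\exp((t'-t)\mathsf h/2),\qquad\|e^t\mathrm{Ad}(\gamma(t)^{-1})Y-\mathsf e\|\le Ce^{t-t_+}.$$

(c) $\|\mathrm{Ad}(\gamma(t)^{-1})E\|\le Ce^{-ct}$.

*Proof.* For a nonzero triple in $\mathfrak s$, consider the Slodowy slice $\mathsf e+\mathfrak z$, where $\mathfrak z=\ker(\mathrm{ad}\,\mathsf f|_{\mathfrak s})$. We have $\mathfrak s=[\mathfrak s,\mathsf e]\oplus\mathfrak z$. The flow $\pi_t=e^t\mathrm{Ad}\exp(-t\mathsf h/2)$ fixes $\mathsf e$. For $t\geq0$ it expands $\mathfrak z$ by at least $e^t$, in a norm making the weight spaces orthogonal.

Every nilpotent $Y\ne\mathsf e$ in the slice has an orbit of larger dimension than that of $\mathsf e$. Indeed, $[\mathfrak s,Y]+\mathfrak z=\mathfrak s$ holds near $\mathsf e$, and hence on the whole slice by applying $\pi_t$. The sum is not direct: $Y\in[\mathfrak s,Y]$ by Jacobson–Morozov, so both summands contain $Y-\frac12[\mathsf h,Y]\ne0$.

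We prove (a) and (b) for $Y$ in any compact set $\Omega$ of nonzero nilpotents of $\mathfrak s$, by descending induction on the least orbit dimension in $\Omega$. By Jacobson–Morozov and transversality, finitely many triples suffice to write every $Y\in\Omega$ as
$$Y=\mathrm{Ad}(b)(\mathsf e+v),\qquad|b|<1,\quad v\in\mathfrak z,\quad\|v\|<1.$$
For $t>0$ put $\gamma(t)=b\exp(t\mathsf h/2)$, until the time $t_+$ at which $\|\pi_{t_+}v\|=1$. If $v=0$, take $t_+=\infty$. Then (b) holds on this interval. The nilpotent points $\mathsf e+v'$ with $\|v'\|=1$ form a compact set with larger orbit dimensions, so we can continue from $\mathsf e+\pi_{t_+}v$ by induction.

For (c), consider the closed set
$$\mathcal C=\mathrm{Ad}(G)(\mathfrak v\times\mathbb RE)=\mathrm{Ad}(K)(\mathfrak v\times\mathbb RE).$$
It is stable under scaling either coordinate. Suppose $(\mathsf e,E')\in\mathcal C$. By (5), $[\mathsf e,E']=0$, so $E'$ has only nonnegative $\mathsf h$-weights. Its weight-zero component $E_0=\lim_{t\to\infty}\mathrm{Ad}\exp(-t\mathsf h/2)E'$ commutes with the whole triple, and $(\mathsf e,E_0)\in\mathcal C$. If $E_0\ne0$, then $\mathsf e\in[E_0,\mathfrak s]$ by (5). This makes $\mathsf e$ orthogonal to $\mathsf f$ for the Killing form, which is false. Thus $E_0=0$.

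So for some $t_0$, the map $\mathrm{Ad}\exp(-t_0\mathsf h/2)$ shrinks all such $E'$ by a factor of at least $4$. By compactness, it shrinks $E'$ by a factor of at least $2$ whenever $(Y',E')\in\mathcal C$ with $Y'$ close enough to $\mathsf e$. By (b), this applies to the pair $\mathrm{Ad}(\gamma(t)^{-1})(e^tY,E)$ outside boundedly many time intervals of bounded length. This proves (c). $\square$

Fix $\mathcal T$ for all the ideals $\mathfrak s$, including in it the zero triple and the triples $(E,H,E^-)$. From now on all triples come from $\mathcal T$.

**Definitions.** Let $\eta$ be a coupling on $X^k$. We write $\eta_I$ for its marginal on $X^I$.

A set $I\subset\{1,\dots,k\}$ is *$\ell$-movable* if $\eta$ is invariant under some $\exp(\mathbb RZ)$, $Z\in\mathfrak g^k$, with $\|Z_i-\mathsf e_i\|\le e^{-\ell}$ for all $i$, where $\mathsf e_i\ne0$ exactly for $i\in I$.

A *contraction of $\eta$ of length $\ell$* is a map $\gamma:[0,\ell]\to G^k$ whose coordinates satisfy Lemma 6(a), together with a set $\mathcal B\ni0,\ell$ of at most $Ck$ break times. On each interval between break times we require triples such that:

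- $\gamma_i(t)^{-1}\gamma_i(t')=\exp((t'-t)\mathsf h_i/2)$;
- for each $t$, the coupling $\eta\gamma(t)$ is invariant under some $\exp(\mathbb RZ)$ with $\|Z_i-\mathsf e_i\|\le Ce^{-\mathrm{dist}(t,\mathcal B)}$.

The contraction *ends at* $\eta\gamma(\ell)$.

**Proposition 7.** Let $k\ge2$, $\ell\ge1$ and $R\ge Ck\ell$. Let $\xi$ be an invariant coupling and $g\in S^k$ be $R$-separated.

(i) There is a contraction of $\xi g$ of length at most $Ck\ell$, ending at a coupling $\eta'$ for which the indices split into two nonempty $\ell$-movable sets.

(ii) Each marginal $\eta'_{I'}$, after translation by an element of $K^{I'}$, has a contraction of length at most $Ck\ell$ ending at $\xi_{I'}g''$. Here $g''\in S^{I'}$ is $(R-Ck\ell)$-separated.

*Proof.* (i) We may assume $g_1=1$. Apply (6) to $g_2^{-1}$. For some ideal $\mathfrak s$ we find $Z\in\mathbb RH+\mathfrak v$ such that, after normalisation,
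$$\mathrm{Ad}(g_i^{-1})Z=zH+Y_i,\qquad Y_i\in\mathfrak v,\qquad\max_i\|Y_i\|=1,\qquad|z|+\|Y_1\|\le Ce^{-cR}.$$
Let $\tau_i=-\log\|Y_i\|\in[0,\infty]$. Put $\gamma_i(t)=1$ for $t\le\tau_i$, using the zero triple, and $\gamma_i(t)=\gamma_{Y_i/\|Y_i\|}(t-\tau_i)$ afterwards. There are at most $Ck$ break times, including $0$ and the $\tau_i$. Choose a positive $t_*\le Ck\ell$ whose distance from all of them is at least $C'\ell$, where $C'$ is a large constant.

The coupling $\xi g\gamma(t)$ is invariant under the flow generated by
$$\big(e^t\mathrm{Ad}(\gamma_i(t)^{-1})(zH+Y_i)\big)_i.$$
For $t\le t_*$, the contribution of $zH$ is at most $Ce^{Ct_*-cR}\le e^{-t_*}$. Thus $\gamma|_{[0,t_*]}$ is a contraction, and $\{i:\tau_i<t_*\}$ is nonempty and $\ell$-movable for $\eta'=\xi g\gamma(t_*)$.

Its complement contains the index $1$. Since every $g_i$ fixes $E$, the flow generated by $(\mathrm{Ad}(\gamma_i(t_*)^{-1})E)_i$ also preserves $\eta'$. Its coordinates equal $E$ on the complement, and have norm at most $e^{-\ell}$ elsewhere by Lemma 6(c). So the complement is $\ell$-movable too.

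(ii) Write $\gamma_i(t_*)\in s_i\exp(t_iH/2)K$ with $s_i\in S$ and $|t_i|\le Ck\ell$, and remove the factors in $K$. Let $t_{\min},t_{\max}$ be the extreme values of $t_i$ on $I'$. The map
$$t\mapsto\big(\exp((t+t_{\min}-t_i)_+H/2)\big)_{i\in I'},\qquad0\le t\le t_{\max}-t_{\min},$$
is a contraction, with $Z_i=\min(1,e^{t+t_{\min}-t_i})E$. It ends at the tuple $g_is_i\exp(t_{\max}H/2)$, and each point has moved a total distance at most $Ck\ell$. Left translation by $\exp(-t_{\max}H/2)$ puts this tuple in $S^{I'}$. $\square$

## 5. Entropy under contraction

Write $\mathrm{KL}$ for relative entropy and $\mathcal I$ for mutual information. For a random point $y\in X^k$, put $D(y)=\mathrm{KL}(\mathrm{law}(y)\,|\,m^k)$. Its conditional version is $D(y|\zeta)=D(y)+\mathcal I(y;\zeta)$. Conditioning increases $D$, and $D(y,y')=D(y')+D(y|y')\ge D(y)+D(y')$. We also use data processing and the Donsker–Varadhan inequality
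$$\mu(f)\le\mathrm{KL}(\mu|\nu)+\log\nu(e^f).\tag{7}$$

For $y\sim\mu$, let $D_\rho(\mu)=D(y\omega)$, where the $\omega_i$ are noises of scale $\rho$. By (4) and (7), $\mathbb E\log w(y_i)\le C(1+D(y_i))$. Hence, for any coupling $\eta$,
$$D_\rho(\mu)\le D(y\omega|y)\le C\sum_i(\rho+D(y_i))\le Ck\big(\rho+\mathrm{KL}(\mu|\eta)\big).\tag{8}$$
We consider only measures $\mu$ with finite relative entropy with respect to a coupling. Define
$$\bar D_r(\mu)=\frac1r\int_r^{2r}D_\rho(\mu)\,d\rho,\qquad F_{r,\lambda}(\eta)=\sup_{\mathrm{KL}(\mu|\eta)<\infty}\big(\bar D_r(\mu)-\lambda\,\mathrm{KL}(\mu|\eta)\big).$$
The supremum over $\mu$ is what will make exceptional sets exponentially small.

### Comparing noises

A *box* is a product $B=\prod B_i\subset\mathfrak l^k$ of symmetric convex bodies, where $B_i$ lies between the balls of radii $e^{-1.1\rho_i}$ and $e^{-0.9\rho_i}$ for some scale $\rho_i$. By the Baker–Campbell–Hausdorff formula, a product of boundedly many elements of $\exp(CB)$ lies in $\exp(C'B)$. A random element of $L^k$ has *shape $B$* if it lies in $\exp(CB)$ and has Haar density at most $C^k/\mathrm{vol}\,B$.

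Let $B,B'$ be boxes. Suppose $\zeta\in\exp(CB')$, and that its conditional density given a random variable $v$ is at most $C^k/\mathrm{vol}\,B$. Comparison with the uniform measure on $\exp(CB')$ gives
$$\mathcal I(v;\zeta)\le Ck+\log(\mathrm{vol}\,B'/\mathrm{vol}\,B).\tag{9}$$

Now let $\omega$, $\omega'$ and the pair $(y,\epsilon)$ be independent; $\epsilon$ may depend on $y$. Suppose $\omega$ has shape $B$ and $\epsilon,\omega,\omega'\in\exp(CB')$. Then
$$D(y\epsilon\omega)\le D(y\omega')+Ck+\log(\mathrm{vol}\,B'/\mathrm{vol}\,B).\tag{10}$$
Indeed, for $\zeta=\omega'^{-1}\epsilon\omega$ we have $D(y\omega'\zeta)\le D(y\omega'\zeta|\zeta)=D(y\omega')+\mathcal I(y\omega';\zeta)$, and (9) applies.

For $g\in G^k$ and $\rho'=\rho+C\max|g_i|$, two applications of (10) give
$$D_\rho(\mu g)\le D_{\rho'}(\mu)+Ck\le D_\rho(\mu)+Ck(1+\rho'-\rho).$$
Consequently
$$|\bar D_r(\mu g)-\bar D_r(\mu)|\le Ck(1+\max|g_i|).\tag{11}$$
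The same bound holds for $F_{r,\lambda}$, which is finite for $\lambda\ge Ck$ by (8).

**Lemma 8 (midpoint inequality).** Let $M=\sqrt r$ and $a=(\exp M\mathsf h_i)_i$. Then
$$\bar D_r(\mu a)+\bar D_r(\mu a^{-1})\le2\bar D_r(\mu)+Ck.$$

*Proof.* Fix an eigenbasis of each $\mathrm{ad}\,\mathsf h_i$ on $\mathfrak l$. The eigenvalues are integers in $[-n,n]$. For $u=(u_j)_{|j|\le n}$ of size at most $CM$ and $\rho\in[r,2r]$, let $B_\rho(u)$ be the box with half-side $e^{-\rho+u_j}$ along the basis vectors of eigenvalue $j$. Put $f_\rho(u)=D(y\exp Y)$, where $y\sim\mu$ and $Y$ is independent and uniform in $B_\rho(u)$. By (10), any independent element of this shape gives the same value up to $Ck$, and $|f_\rho(u)-f_\rho(v)|\le CkM$.

We first show that, for coordinatewise minimum and maximum,
$$f_\rho(u)+f_\rho(v)\le f_\rho(u\wedge v)+f_\rho(u\vee v)+Ck.\tag{12}$$
Take independent $\omega_0,\omega_1,\omega_2$ of shapes $B_\rho(u\wedge v),B_\rho(u),B_\rho(v)$, and put $y_0=y\omega_0$. Data processing gives $\mathcal I(\omega_1;y_0\omega_1\omega_2)\le\mathcal I(\omega_1;y_0\omega_1)$, that is,
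$$D(y_0\omega_1\omega_2\omega_1^{-1}|\omega_1)-D(y_0\omega_1\omega_2)\le D(y_0)-D(y_0\omega_1).$$
Here $\omega_0\omega_1$ has shape $B_\rho(u)$. Given $\omega_1$, the element $\omega_0\omega_1\omega_2\omega_1^{-1}$ has shape $B_\rho(v)$. Finally, $\omega_0\omega_1\omega_2$ has shape $B_\rho(u\vee v)$: for the density bound, note that two values of $\omega_1$ compatible with a given product $\omega_1\omega_2$ differ by an element of $\exp(CB_\rho(u\wedge v))$. This proves (12).

Let $f$ be the average of $f_\rho$ over $[r,2r]$, and put $\Delta_vf(u)=f(u+v)-f(u)$. Adding $t\mathbf 1$ to $u$ merely shifts the interval of integration. For arguments of size $O(M)$ this gives
$$|\Delta_vf(u+t\mathbf 1)-\Delta_vf(u)|\le CkM^2/r=Ck.\tag{13}$$

Suppose $u$ is not constant, and let $\alpha>\alpha'$ be its two largest distinct values. Put $v=(\alpha-\alpha')\mathbf 1_{\{j:u_j=\alpha\}}$, $u'=u-v$ and $u''=(\alpha+\alpha')\mathbf 1-u$. Then $u''\ge u'$, with equality on the support of $v$. By (12) and (13),
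$$\Delta_vf(u')\le\Delta_vf(u'')+Ck\le\Delta_vf(-u)+Ck.$$
Equivalently, $f(u)+f(-u)\le f(u')+f(-u')+Ck$.

Start from $u_j=jM$, for which $f(\pm u)=\bar D_r(\mu a^{\pm1})+O(k)$. After at most $2n$ such steps $u$ is constant. Then (13) gives $f(u)+f(-u)\le2f(0)+Ck$. $\square$

### Resampling along a flow

Let $\eta$ be invariant under a one-parameter group $u(s)$. Let $y\sim\mu$ and $\kappa=\mathrm{KL}(\mu|\eta)$. Take $s$ uniform on $[0,1]$ and independent of $y$. Put $z=yu(-s)$, with law $\mu'$. Let $s'$ be a conditionally independent copy of $s$ given $z$, and put $\sigma=s'-s$ and $\iota=\mathcal I(z;s)$.

Both $zu(s)$ and $zu(s')=yu(\sigma)$ have law $\mu$. Moreover,
$$\mathrm{KL}(\mu'|\eta)=\kappa-\iota,\quad\ \mathcal I(z;s,s')\le2\iota,\quad\ \mathcal I(y;\sigma)\le\iota,\quad\ \mathbb E\log\frac1{|\sigma|}\le2\iota+2.\tag{14}$$
The first identity holds because the law of $z$ given $s$ has relative entropy $\kappa$. Conditional independence gives $\mathcal I(s;s')+\mathcal I(z;s'|s)=\iota$. This yields the next two bounds, since $\mathcal I(y;s,s')=\mathcal I(z;s'|s)$. For the last, apply (7) to $-\frac12\log|s-s'|$ and Lebesgue measure on the square.

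**Proposition 9.** If $\lambda\ge Ck$ and a contraction of $\eta$ of length $\ell$ ends at $\eta'$, then
$$F_{r,\lambda}(\eta)\le F_{r,\lambda}(\eta')+Ck\ell/\sqrt r+Ck^2\sqrt r.$$

*Proof.* Put $M=\sqrt r$ and divide the contraction into steps of length $2M$. At most $Ck$ steps come within $CM$ of a break time, and each of these costs at most $CkM$ by (11). It remains to prove
$$F_{r,\lambda}(\eta)\le F_{r,\lambda}(\eta a)+Ck,\qquad a=(\exp M\mathsf h_i)_i,$$
whenever $\eta$ is invariant under $\exp(\mathbb RZ)$ with $\|Z_i-\mathsf e_i\|\le e^{-CM}$.

Resample a measure $\mu$ along $u(s)=\exp(se^{2M}Z)$, and let $\nu$ be the law of $z$ given $(s,s')$. By (3), $u(s)$ equals $a\exp(s\mathsf e)a^{-1}$ times a bounded element on the right. Put $b=\exp(s\mathsf e)\exp(\sigma^{-1}\mathsf f)$, coordinatewise. Then
$$\exp(s\mathsf e)a^{-1}=ba^{-1}\epsilon_1,\qquad\exp(s'\mathsf e)a^{-1}=ba\,\epsilon_2.$$
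In each nonzero coordinate, $\mathrm{Ad}\,\epsilon_1$ and $\mathrm{Ad}\,\epsilon_2$ are the images of the $\mathrm{SL}_2(\mathbb R)$ matrices
$$\begin{pmatrix}1&0\\-e^{-2M}/\sigma&1\end{pmatrix},\qquad\begin{pmatrix}e^{-2M}&\sigma\\-1/\sigma&0\end{pmatrix}.$$
So all coordinates of $b,\epsilon_1,\epsilon_2$ have length at most $C(1+\log(1/|\sigma|))$. Using convexity, (11), Lemma 8 and (14), we get
$$\begin{aligned}2\bar D_r(\mu)&\le\mathbb E\big[\bar D_r(\nu u(s))+\bar D_r(\nu u(s'))\big]\\&\le\mathbb E\big[\bar D_r(\nu aba^{-1})+\bar D_r(\nu aba)\big]+Ck(1+\iota)\\&\le2\,\mathbb E\bar D_r(\nu a)+Ck(1+\iota)\\&\le2\bar D_r(\mu'a)+Ck(1+\iota).\end{aligned}$$
Since $\mathrm{KL}(\mu'a|\eta a)=\kappa-\iota$, the term $Ck\iota$ is absorbed when $\lambda\ge Ck$. $\square$

## 6. Independent copies

In this section $T=e^{C_0r}$, where $C_0$ is a large constant, and $\rho\in[r,2r]$.

**Lemma 10.** Fix a nonzero triple. Let $s_0=0$ and $T^{j-1/4}\le|s_j|\le2T^j$ for $1\le j<N$. Let $x$ be a random point of $X$, and put $V_j=x\exp(s_j\mathsf e)\omega_j$, with noises of scale $\rho$. Then
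$$D(V_0,\dots,V_{N-1})\le CN(N+D(x)).$$

*Proof.* Each $D(V_j)$ is at most $D(x)$. Fix $j\ge1$. Take an independent $t$, uniform on $[0,T^{1/2-j}]$, and put $\tilde x=x\exp(-t\mathsf h)$. Then
$$V_l=\tilde x\exp(s_l\mathsf e)\zeta_l,\qquad\zeta_l=\exp(t(\mathsf h+2s_l\mathsf e))\,\omega_l.$$
For $l<j$ we have $\|t(\mathsf h+2s_l\mathsf e)\|\le CT^{-1/2}\le e^{-\rho}$. By (9),
$$\mathcal I(V_j;V_{<j}|\tilde x)\le\mathcal I(\tilde x,t,\omega_j;\zeta_{<j})\le CN.$$
Hence $D(V_j|V_{<j})\le D(V_j|V_{<j},\tilde x)\le D(\tilde x,V_j)+CN$.

If $x$ had law $m$, the pair $(\tilde x,V_j)$ would have density
$$f(x',v)=\mathbb E_t\,P_\rho\big(x'\exp(s_j\mathsf e)\exp(t(\mathsf h+2s_j\mathsf e)),v\big).$$
By (2) and (4),
$$\int f(x',v)^2\,dm(x')\le1+CT^{-\beta/4}e^{4(n+1)r}w(v)^2\le Cw(v)^2.$$
For general $x$, data processing shows that the law of $(\tilde x,V_j)$ has relative entropy at most $D(x)$ with respect to $f\,m^2$. Applying (7) to $\log(f/w^2)$ gives
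$$D(\tilde x,V_j)\le D(x)+\mathbb E\log f\le2D(x)+C+2\,\mathbb E\log w(V_j)\le C(1+D(x)).$$
Now sum over $j$ using the chain rule. $\square$

Let $N\ge2$, and put $r^+=C_1Nr$ and $\rho^+=C_1N\rho$. We fix the constant $C_1\ge2$ so large that, for $|s|\le2T^N$, both $\|\mathrm{Ad}\exp(s\mathsf e)\|$ and the factor $C(1+|s|)^C$ in (3) are at most $e^{r^+/2}$.

Let $I\sqcup J$ be a partition of the indices. Write $D_{\rho,\rho'}$ for the variant of $D_\rho$ with noise of scale $\rho$ on $I$ and scale $\rho'$ on $J$.

**Lemma 11.** Let $I$ be $3r^+$-movable for $\eta$, and let $\kappa=\mathrm{KL}(\mu|\eta)$. There is a random probability measure $\nu$ with $\mathbb E\,\mathrm{KL}(\nu|\eta)\le N\kappa$ such that, for all $\rho\in[r,2r]$ and $\rho'\in[r,2r^+]$,
$$D_{\rho,\rho'}(\mu)\le D_{\rho'}(\mu_J)+\frac1N\,\mathbb ED_{\rho^+,\rho'}(\nu)+CkN(1+\kappa).$$

*Proof.* Let $Z$ witness movability. We build a Markov chain starting from $y^0\sim\mu$. For $1\le j<N$, consider the resampling of $\mu$ along $u(s)=\exp(sT^jZ)$. Draw $\sigma_j$ from the law of $\sigma$ given $y=y^{j-1}$, and put $y^j=y^{j-1}u(\sigma_j)$. Then
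$$y^j=y^0\exp(s_jZ)\sim\mu,\qquad s_j=\sum_{1\le l\le j}\sigma_lT^l.$$
Let $\Sigma=(\sigma_1,\dots,\sigma_{N-1})$, and let $\nu$ be the law of $y^0$ given $\Sigma$. The chain rule, the Markov property and (14) give
$$\mathcal I(y^0;\Sigma)\le\sum_j\mathcal I(y^{j-1};\sigma_j)\le(N-1)\kappa.$$
Thus $\mathbb E\,\mathrm{KL}(\nu|\eta)\le N\kappa$.

Obtain $\hat y$ from $y^0_I$ by adding noise of scale $\rho^+$, and $W$ from $y^0_J$ by adding noise of scale $\rho'$. For $i\in I$ and $0\le j<N$, put $V_i^j=\hat y_i\exp(s_j\mathsf e_i)\omega_i^j$, with noises of scale $\rho$. Write $V^j$ and $V_i$ for the rows and columns of this array $V$.

By (3) and the choice of $C_1$, the point $y^j$ differs from $(\hat y\exp(s_j\mathsf e),y_J^0)$ by $O(e^{-\rho})$ on $I$ and by $O(e^{-\rho'})$ on $J$. So (10) gives
$$D_{\rho,\rho'}(\mu)\le D(V^j,W)+Ck\le D_{\rho'}(\mu_J)+D(V^j|W,\Sigma)+Ck.\tag{15}$$
Next,
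$$\sum_jD(V^j|W,\Sigma)\le D(V,W|\Sigma)\le D(\hat y,W|\Sigma)+\sum_{i\in I}D(V_i|\Sigma).\tag{16}$$
For the second inequality, fix $\Sigma$. The difference $D(V,W)-\sum_iD(V_i)$ is the relative entropy of $(V,W)$ with respect to $\bigotimes_i\mathrm{law}(V_i)\otimes m^J$. The $V_i$ are obtained from the $\hat y_i$ by independent randomisations. So this is at most the corresponding relative entropy of $(\hat y,W)$, which is at most $D(\hat y,W)$.

If all $|\sigma_j|\ge T^{-1/8}$, Lemma 10 applies to each $V_i$. By (14) and Markov's inequality, the complementary event has probability at most $CN(1+\kappa)/r$. On that event we use (8) instead. In total,
$$D(V_i|\Sigma)\le CN(N+N\kappa)+CNr\cdot\frac{N(1+\kappa)}r\le CN^2(1+\kappa).$$
Since $D(\hat y,W|\Sigma)=\mathbb ED_{\rho^+,\rho'}(\nu)$, averaging (15) over $j$ and using (16) proves the lemma. $\square$

**Proposition 12.** Suppose both $I$ and $J$ are $3r^+$-movable for $\eta$. If $\lambda_1,\lambda_2,\lambda_3\ge0$ and $\lambda\ge\lambda_1+\lambda_2+\lambda_3+CkN$, then
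$$F_{r,\lambda}(\eta)\le F_{r,\lambda_1}(\eta_J)+\frac1NF_{r^+,\lambda_2}(\eta_I)+\frac1{N^2}F_{r^+,\lambda_3}(\eta)+CkN.$$

*Proof.* Apply Lemma 11 to any measure $\nu$, with the roles of $I$ and $J$ exchanged and with scale $\rho^+$ on $I$. Averaging over $\rho$ gives
$$\frac1r\int_r^{2r}D_{\rho^+,\rho}(\nu)\,d\rho\le F_{r^+,\lambda_2}(\eta_I)+\frac1NF_{r^+,\lambda_3}(\eta)+CkN+(\lambda_2+\lambda_3+CkN)\,\mathrm{KL}(\nu|\eta).$$
Now apply Lemma 11 to $\mu$ with $\rho'=\rho$, and average over $\rho$. Insert the bound above, together with $\bar D_r(\mu_J)\le F_{r,\lambda_1}(\eta_J)+\lambda_1\kappa$ and $\mathbb E\,\mathrm{KL}(\nu|\eta)\le N\kappa$. $\square$

## 7. Proof of Theorem 1

**Proposition 13.** The following holds for every sufficiently large constant $q$. Let $\xi$ be an invariant coupling, let $g\in S^k$ be $R$-separated, and let $\max(r_0,\sqrt R)\le r\le R$. Then
$$F_{r,\lambda}(\xi g)\le\Theta,\qquad\text{where }\lambda=k^q\sqrt{R/r},\quad\Theta=k^qr\sqrt{r/R}.$$

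*Proof.* We use induction on $k$ and, for fixed $k$, on $\lceil R/r\rceil$. The constants $C,c$ below do not depend on $q$.

For $k=1$, data processing gives $F_{r,\lambda}\le0$. For $k\ge2$ and $r\ge k^{-q}R$, (8) gives $F_{r,\lambda}\le Ckr\le\Theta$. So assume $k\ge2$ and $r<k^{-q}R$.

Apply Proposition 7 with $\ell=200C_1^4k^2r$. We obtain $\eta'$ and movable sets $I,J$, labelled so that $x=|I|/k\in[1/k,1/2]$. Put
$$N=\lceil64C_1^3x^{-2}\rceil,\qquad r^+=C_1Nr,\qquad R'=R-Ck^3r,$$
where $R'$ is the separation given by Proposition 7(ii). Then $3r^+\le\ell$. For large $q$ we have $\sqrt{R/R'}\le1+x/4$ and $ck^{q-2}\le R'/r^+\le R/(4r)$. Set
$$\lambda_1=|J|^q\sqrt{R'/r},\qquad\lambda_2=|I|^q\sqrt{R'/r^+},\qquad\lambda_3=k^q\sqrt{R'/r^+}.$$
For large $q$, each of these exceeds $Ck$, and
$$\lambda_1+\lambda_2+\lambda_3\le\lambda(1-x+2N^{-1/2})\le\lambda(1-3x/4)\le\lambda-CkN.$$

Pass from $\xi g$ to $\eta'$ by Proposition 9, and apply Proposition 12. For each of the three resulting terms, Proposition 7(ii), (11) and Proposition 9 return us to an $R'$-separated tuple in $S$, to which the inductive hypothesis applies. All contractions have length at most $Ck^3r$, so the errors total at most $Ck^4\sqrt r$. Therefore
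$$F_{r,\lambda}(\xi g)\le\Theta\sqrt{R/R'}\,\Big[(1-x)^q+C_1^{3/2}N^{1/2}x^q+C_1^{3/2}N^{-1/2}\Big]+Ck^4\sqrt r.$$

For large $q$, the three terms in the bracket are at most $1-x$, $9C_1^3x^{q-1}\le x/8$, and $x/8$. So the right side is at most $\Theta(1-x/2)+Ck^4\sqrt r$. Since $r\ge\sqrt R$, we have $\Theta x/2\ge k^{q-1}\sqrt r/2$, which absorbs the last term. $\square$

**The group $S$ has rate $k^{-6q}$.** The estimate is trivial if $k=1$ or $R\le k^{6q}$. Otherwise put $\eta=\xi g$ and $r=k^{-3q}R\ge\sqrt R$. For large $q$, Proposition 13 gives, for every $\mu$,
$$\bar D_r(\mu)\le k^{-q/2}r+k^{5q/2}\,\mathrm{KL}(\mu|\eta).\tag{17}$$

Let $\Phi=\bigotimes\phi_i-\prod m(\phi_i)$, with $\phi_i$ as in Theorem 2. Take one of the vectors $E$ from §4. Its diagonal flow preserves $\eta$, so $\eta(\Phi)=\eta(\Psi)$, where
$$\Psi(y)=\int_0^1\Phi(y\exp(tTE))\,dt,\qquad T=e^{c_0r}.$$
Choose $c_0\le1$, independently of $q$, so small that $\|\Psi\|_{\rm Lip}\le Ck\Lambda e^{r/2}$. Telescoping the product and using (2) gives $m^k(\Psi^2)\le Ck\Lambda^2T^{-\beta}$.

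Put $\varepsilon=C'k\Lambda T^{-\beta/4}$ with $C'$ large. Then $m^k\{|\Psi|>\varepsilon\}\le T^{-\beta/2}$, and noise of scale $\rho\ge r$ changes $\Psi$ by at most $\varepsilon$.

Let $\Omega=\{|\Psi|>2\varepsilon\}$. If $\eta(\Omega)>0$, take $\mu=\eta(\cdot\,|\,\Omega)$. After adding noise, $\mu$ is carried by $\{|\Psi|>\varepsilon\}$. Hence, for large $q$,
$$\bar D_r(\mu)\ge\beta c_0r/2\ge2k^{-q/2}r.$$
Since $\mathrm{KL}(\mu|\eta)=-\log\eta(\Omega)$, (17) yields $\eta(\Omega)\le e^{-R/k^{6q}}$. Thus
$$|\eta(\Phi)|\le2\varepsilon+2\eta(\Omega)\le Ck\Lambda e^{-R/k^{6q}}.$$

**From $S$ to $G$.** Apply Lemma 5 once for each noncompact simple ideal, with its vector $E$ and $b(t)=\exp(-tH/2)$. This shows that $UA$ has rate $\delta=ck^{-6q}$. Absorbing the $K$-components of the $g_i$ into the functions gives the same rate for $G$.

**General test functions.** Let $\|\Phi\|_{\rm Lip}\le1$ and $\eta=\xi g$. After adding noise of scale $\rho$, the measure $\eta$ has density $f(z)=\eta\big(\bigotimes_iP_\rho(\cdot,z_i)\big)$, and $\eta(\Phi)$ changes by at most $Ce^{-\rho}$.

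If $w(z_i)\le e^\rho$ for all $i$, then (4) and the rate for $G$ give $|f(z)-1|\le Ck^2e^{Ck\rho-\delta R}$. The remaining $z$ have $m^k$-measure at most $Cke^{-c\rho}$. Use $\|f-1\|_1=2\int(1-f)_+\,dm^k$ and take $\rho=c\delta R/k$. We obtain
$$|\eta(\Phi)-m^k(\Phi)|\le\min\big(2,\ Ck^2e^{-cR/k^{6q+1}}\big).$$
This bound is trivially true if $\rho<r_0$. For large $p$ the right side is at most $6e^{-R/k^p}$: use the first entry when $R\le k^p$, and the second otherwise. $\square$

## 8. Proofs of Proposition 3 and Corollary 4

*Proof of Proposition 3.* For a suitable $C$, the elements $g_j=\exp(je^{CR}E)$, $1\le j\le k$, are $R$-separated. Since $R\ge k$, the map $x\mapsto(xg_j)_j$ is $e^{C'R}$-Lipschitz. Let $Y$ be the image under this map of a fixed compact set of measure at least $3/4$. Then $Y$ is covered by $C(e^{C'R}/\varepsilon)^n$ balls of radius $\varepsilon$. Its $\varepsilon$-neighbourhood therefore has measure at most
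$$C(e^{C'R}/\varepsilon)^n(C\varepsilon)^{nk}.$$
This is at most $1/4$ for $\varepsilon=ce^{-2C'R/k}$. For $\Phi=\min(\varepsilon,d(\cdot,Y))$ we get $\xi g(\Phi)\le\varepsilon/4$ and $m^k(\Phi)\ge3\varepsilon/4$. $\square$

*Proof of Corollary 4.* The action on $\Gamma\backslash G$ has strong spectral gap (see [BEG, §1.1]). Let $o$ be the identity coset and $\Phi=(\varepsilon-d(\cdot,(o,\dots,o)))_+$. Then $m^k(\Phi)\ge\frac\varepsilon2(c\varepsilon)^{nk}$. For large $p'$, Theorem 1 applied to the diagonal coupling gives a point $x=\Gamma g^{-1}$ with $\Phi(xg_1,\dots,xg_k)>0$. This means that $d_G(g_i,g\gamma_i)<\varepsilon$ for suitable $\gamma_i\in\Gamma$. $\square$
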